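\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\lax}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Uin}{U^{\rm in}}

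\begin{document}

\title{Fast flow asymptotics for randomly forced viscous fluids near stable shear flows and a kinetic SPDE for the mean flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a two-dimensional fluid with dissipation $\nu(-\Delta)^\gamma$ and a random force of size $\sqrt\nu$, over times of order $1/\nu$, starting from a stable monotone shear flow. For every $\gamma>1$ we prove that, as $\nu\downarrow0$, the flow converges to a shear flow whose profile solves a nonlinear and nonlocal SPDE, for as long as this profile stays stable. The drift is the Reynolds force predicted by the kinetic theory of Bouchet, Nardini and Tangarife. For the Navier--Stokes equations, $\gamma=1$, we obtain the same drift for a force of size $\nu^{1/2+p}$, for every $p>0$.
\end{abstract}

\section{Introduction}

Let an ideal incompressible fluid fill the cylinder $\T\times\R$. Its vorticity $\Omega$ is carried by the velocity field $\mathbf v$ that it generates,
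\[
\partial_t\Omega+\mathbf v\cdot\nabla\Omega=0,\qquad \operatorname{curl}\mathbf v=\Omega,\qquad \operatorname{div}\mathbf v=0,
\]
and every shear flow $\mathbf v=(U(y),0)$ is a steady state. Now add a weak dissipation and a weak random force:
\begin{equation}\label{i1}
\partial_t\Omega+\mathbf v\cdot\nabla\Omega=-\nu(-\Delta)^\gamma\Omega+\sqrt\nu\,\partial_t\mathcal W,\qquad \mathbf v(0)=(\Uin(y),0).
\end{equation}
These are the Navier--Stokes equations if $\gamma=1$, and their hyperviscous version if $\gamma>1$. With the factor $\sqrt\nu$, both perturbations need a time of order $1/\nu$ to have an effect of order one. On that time scale the equation reads
\begin{equation}\label{i2}
\partial_t\Omega+\frac1\nu\,\mathbf v\cdot\nabla\Omega=-(-\Delta)^\gamma\Omega+\partial_t\mathcal W,
\end{equation}
with a new Wiener process, and we want to find its limit as $\nu\downarrow0$.

Cerrai and Freidlin \cite{CF} answered this question, in the same scaling, for a scalar carried by a \emph{prescribed} planar flow. Their limit is an SPDE on the graph of the streamlines, obtained by averaging the diffusion and the noise along each streamline. Rougher noises were treated in \cite{CX}. For a shear flow on the cylinder the graph is the line $\{y\in\R\}$, and this recipe suggests a linear equation for the profile $U$.

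In \eqref{i2}, however, the velocity depends on the unknown. The noise creates velocity fluctuations of size $\sqrt\nu$. Their quadratic effect on the mean flow, the Reynolds stress, is of size $\nu$ and is multiplied by $1/\nu$. Bouchet, Nardini and Tangarife \cite{BNT} argued, by formal stochastic averaging in a model with linear friction, that this stress can be computed from the Euler equations linearized at the current profile. The outcome is a closed \emph{kinetic equation} for $U$, related to the quasilinear closure of Farrell and Ioannou \cite{FI}. To justify it, one has to control the interactions among the fluctuations up to times of order $1/\nu$.

The scaling \eqref{i1} is also that of Kuksin's Eulerian limit \cite{K,KS}, where limits of stationary solutions are obtained by compactness, without an effective equation. The closest rigorous result is due to Arbon and Bedrossian \cite{AB}. They proved an averaging principle for the Navier--Stokes equations near the Couette flow in a channel. The $x$-dependent part of their noise has size $\nu^{5/6+}$ on the time scale $1/\nu$, and up to $\nu^{3/4+}$ on shorter time scales. Their averaged equation still depends on $\nu$, and the nonlinear correction to the mean flow is $o(\sqrt\nu)$. Small deterministic forces near the Couette flow are studied in \cite{MRZ}. As far as we know, no kinetic equation has been derived in the scaling \eqref{i1}, for any $\gamma$.

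In the present paper we derive it for every $\gamma>1$. The initial profile may be any smooth, stable, monotone profile that approaches the Couette flow at infinity. Neither $\Uin-y$ nor $\mathcal W$ is assumed to be small. We prove in Theorem \ref{main1} that the $x$-dependent part of the solution of \eqref{i2} tends to zero uniformly, and that the mean profile converges, at a polynomial rate, to the solution of
\begin{equation}\label{i3}
\partial_t\bar U=-(-\partial_y^2)^\gamma\bar U+\cR(\bar U)+\partial_t\bar{\mathcal W},
\end{equation}
for as long as $\bar U$ is stable. Here $\bar{\mathcal W}$ is the $x$-average of the horizontal force, and
\[
\cR(U)(y)=\sum_j\frac1{2\pi}\int_\T\Big(\xi_j\,e_j+\frac12\,U''\xi_j^2\Big)(x,y)\,dx .
\]
The $e_j$ are the $x$-dependent modes of the noise, and $\xi_j$ is the total vertical displacement of a fluid particle under the Euler flow linearized at $U$, with initial vorticity $e_j$. The drift $\cR(U)$ is not zero unless all the $e_j$ vanish. So for a true fluid, averaging along the streamlines misses a term of order one.

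For the Navier--Stokes equations we reach every noise exponent above $1/2$. If the force has size $\si\sqrt\nu$, with $\si=\nu^p$ and $p>0$, Theorem \ref{main2} shows that the flow stays close to a shear flow. It also identifies the mean profile up to an error $o(\si^2)$, the term of order $\si^2$ being given by $\cR$.

The main difficulty is the following. Set $\la=\nu^{1/(2\gamma+1)}$. Shear and dissipation together remove a fluctuation in a time $1/\la$. In that time the noise builds a vorticity of size $\si\la^\gamma$ that oscillates at the scale $\la$. For $\gamma=1$ this is far above the size $\nu^{1/2}$ allowed by the energy estimates of \cite{AB}. The $\nu^{1/3}$ theory of \cite{MZ} requires regularity in a frame moving with the shear, and a force acting at all times destroys such regularity.

We use instead a norm that is pointwise in $y$ and in the time frequency. White noise is essentially bounded in this norm, and the nonlinearity is small as soon as $\si\la^\gamma\ll\la$. This estimate loses a derivative. We recover the loss by showing that the solution is smaller than any power of $\nu$ outside a box of frequencies. That step combines the energy identity with norms of the type introduced by Bourgain \cite{B}.

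Section \ref{s3} is devoted to $\cR$, and Section \ref{s4} to the linearized problem. The nonlinear bounds are proved in Section \ref{s5}. In Sections \ref{s6} and \ref{s7} we identify the limit by freezing the profile on short time intervals, as in Khasminskii's method \cite{Kh}.

\medskip

The case $\gamma=1$ with a force of size exactly $\sqrt\nu$ is not covered here. In that case $\si\la^\gamma=\la$, so there is no small parameter left, and equation \eqref{i3} itself can lose parabolicity (see Remark \ref{neg}). Walls, profiles with critical points, and graphs with vertices also remain to be treated.

\section{Notations and preliminaries}\label{s2}

Let $\T=\R/2\pi\mathbb Z$, with the measure $dx/2\pi$. We write $g=\sum_kg_k(y)e^{ikx}$ and $g_{\ne}=g-g_0$. The frequency dual to $y$ is $\eta$, and Fourier multipliers are identified with their symbols. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ denote the $L^2$ norm and scalar product in all the variables present, and $\jb s=(1+|s|^2)^{1/2}$. H\"older norms include the supremum norm. The norm of $L^q_{\rm ul}$ is the supremum of the $L^q$ norms over the strips $|y-y_0|\le1$. We fix a smooth even function $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

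We set $\Delta_k=\partial_y^2-k^2$, $A=(-\Delta)^\gamma$, $A_k=(-\Delta_k)^\gamma$ and
\[
u[g]=(u_1[g],v[g])=(-\partial_y,\partial_x)\Delta^{-1}g_{\ne}.
\]
On the mode $k\neq0$ this is a convolution whose kernel is bounded by $e^{-|k||y|}$. Moreover,
\begin{equation}\label{taylor}
(v[g]\,g)_0=-\partial_y\big(u_1[g]\,v[g]\big)_0 .
\end{equation}

\subsection{The equation}

We write the velocity as $(U(t,y),0)+u$, where $u=(u_1,v)=u[f]$ and $f=f_{\ne}$. With the convention $AU=A(U-y)$, the system under study is
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&dU=\big(-\nu AU+(vf)_0\big)\,dt+\si_0\sqrt\nu\,\textstyle\sum_jh_j\,d\beta_j,\\
&df=-\big(U\partial_xf-U''v+(u\cdot\nabla f)_{\ne}+\nu Af\big)\,dt+\si\sqrt\nu\,\textstyle\sum_je_j\,d\beta_j,\\
&U(0)=\Uin,\qquad f(0)=0.
\end{aligned}\right.
\end{equation}
Here $\beta_j(t)=\nu^{-1/2}B_j(\nu t)$, for fixed independent Brownian motions $B_j$. Equation \eqref{i1} is the case $\si=\si_0=1$.

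\begin{Hypothesis}\label{H1}
\begin{enumerate}
\item The index $j$ takes finitely many values. The functions $h_j(y)$ and $e_j(x,y)$ are real Schwartz functions, and $e_j=(e_j)_{\ne}$. Moreover, $\Uin-y\in H^s(\R)$ for every $s$.
\item We have $\gamma\ge1$, $\si=\nu^p$ and $\si_0=\nu^{p_0}$, with $p,p_0\ge0$. If $\gamma=1$, then $p,p_0>0$.
\end{enumerate}
\end{Hypothesis}

An event is said to have \emph{overwhelming probability} if its probability is $1-O(\nu^q)$ for every $q$.

The vorticity $\omega=f-(U-y)'$ solves
\begin{equation}\label{vort}
d\omega+(U\partial_x\omega+u\cdot\nabla\omega+\nu A\omega)\,dt=\sqrt\nu\,\textstyle\sum_j(\si e_j-\si_0h_j')\,d\beta_j .
\end{equation}
The usual two-dimensional energy estimates (see \cite{KS} for the torus) give a unique global solution, continuous in every $H^s$. They also give the following crude bound. By It\^o's formula, all the moments of $\sup_{t\le T/\nu}\|\omega(t)\|$ are bounded uniformly in $\nu$. In the $H^s$ estimate, for an integer $s\geq2$, the transport terms contribute at most
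\[
C(1+\|\omega\|_{H^{3/2}})\|\omega\|_{H^s}^2\le\nu\|A^{1/2}\omega\|_{H^s}^2+C\nu^{-C}(1+\|\omega\|)^C,
\]
by interpolation. Hence there is $C_0=C_0(\gamma)$ such that, for each $T$, with overwhelming probability
\begin{equation}\label{crude}
\sup_{t\le T/\nu}\|\omega(t)\|_{H^{4+\gamma}}\le\nu^{-C_0}.
\end{equation}

\subsection{Stable profiles}

We fix $\alpha\in(0,1/2)$, with $\alpha<2\gamma-2$ if $\gamma>1$ and $\alpha<3p$ if $\gamma=1$. A \emph{profile} is a function $U$ with $U-y\in C^{2,\alpha}(\R)$ and $\inf U'>0$. For $k\ne0$ and $c\in\mathbb C\setminus\R$ we put
\[
T_{k,c}\,\psi=\Delta_k^{-1}\Big(\frac{U''\psi}{U-c}\Big),
\]
so that the Rayleigh equation is $\psi=T_{k,c}\psi$.

\begin{Definition}
For $R\geq1$, $\cS_R$ is the set of profiles such that $\|U-y\|_{C^{2,\alpha}}\le R$, $U'\ge1/R$, and $I-T_{k,c}$ has an inverse of norm at most $R$ in $H^1(\R)$, for all $k\ne0$ and $c\notin\R$. The elements of $\cS=\bigcup_R\cS_R$ are called stable.
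\end{Definition}

This is the limiting absorption principle, the quantitative form of the absence of unstable or embedded eigenvalues used in linear inviscid damping (see \cite{J}). For the Couette flow, $T_{k,c}=0$.

\begin{Hypothesis}\label{H2}
The profile $\Uin$ is stable.
\end{Hypothesis}

\subsection{The small parameters}

Let $\la=\nu^{1/(2\gamma+1)}$. By Hypothesis \ref{H1} we can fix $\delta>0$ such that
\begin{equation}\label{delta}
\max\big(\si\la^{\gamma-1},\ \si_0\la^{\gamma-1},\ \la^{\alpha/16}\big)\le\nu^{2\delta},\qquad \nu\in(0,1).
\end{equation}
Next we choose, in this order, $\iota\in(0,\delta/10]$, a much smaller $\kappa>0$, a large number $M$ and a large integer $m$. We define
\[
\La=\nu^{-\iota},\quad K=\nu^{-\kappa},\quad K_1=K^{\gamma+1},\quad N=\frac K\la,\quad L=\frac\La\la,\quad a=\si\sqrt{\nu L}=\si\la^\gamma\La^{1/2}.
\]
The solution will live on the frequencies $|k|\lesssim K_1$, $|\eta|\lesssim N$. It will be studied on time intervals of length $L$, and $f$ will have size $a$.

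We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on the data, on the exponents above and on $R$, $T$, $M$, $m$. We write $X\lax Y$ if $X\lesssim K^CY$, with an exponent $C$ that depends only on $\gamma$. Thus $\log(1/\nu)\lax1$. Only finitely many such exponents occur, and $\kappa$ is so small that the factors $K^C$ are dominated by the fixed positive powers of $\La$ that appear below. Finally, $\nu$ is always sufficiently small.

\section{The drift induced on the graph}\label{s3}

Let $U$ be a profile and $c\notin\R$. We define $\zeta=y_c+is_c$ by $U(y_c)=\operatorname{Re}c$ and $U'(y_c)s_c=\operatorname{Im}c$. The map $c\mapsto\zeta$ is a bijection of each half-plane, and
\begin{equation}\label{factor}
U(y)-c=(y-\zeta)\,\theta(y),\qquad \theta(y)=U'(y_c)+\frac{U(y)-U(y_c)-U'(y_c)(y-y_c)}{y-\zeta}.
\end{equation}

\begin{Lemma}\label{plemelj}
The following holds, with constants that depend only on $\|U-y\|_{C^{2,\alpha/2}}$ and $\inf U'$.
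\begin{enumerate}
\item The operator $g\mapsto g/(U-c)$ is bounded from $C^{\alpha/2}$ to $H^{-1}$, uniformly in $c$. It extends continuously, in norm, to the closure of each half-plane.
\item For fixed $\zeta$, this operator and $T_{k,c}\in\mathcal L(H^1)$ are Lipschitz functions of $U$ for the norm of $C^{2,\alpha/2}$, uniformly in $k$ and $\zeta$.
\end{enumerate}
In particular, there is $\varepsilon_R>0$ such that, if $U\in\cS_R$ and $\tilde U-y\in C^{2,\alpha}$, then
\begin{equation}\label{open}
\|\tilde U-U\|_{C^{2,\alpha/2}}\le\varepsilon_R\ \Longrightarrow\ \tilde U\in\cS_{R'},\qquad R'=\max(2R,\|\tilde U-y\|_{C^{2,\alpha}}).
\end{equation}
\end{Lemma}

\begin{proof}
We have $|U(y)-c|\asymp|y-\zeta|$, so that $|\theta|\asymp1$. By Taylor's formula, the first derivatives of $\theta$ in $y$, $y_c$ and $s_c$ are bounded by $C\|U''\|_\infty$. Hence $1/\theta$ is bounded in $W^{1,\infty}$ and, by interpolation, uniformly continuous in $\zeta$ with values in $C^{\alpha/2}$. For fixed $\zeta$, $\theta$ is linear in $U$, so $1/\theta\in W^{1,\infty}$ is a Lipschitz function of $U$ for the $C^2$ norm.

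If $\phi\in H^1$, then $G=g\phi/\theta$ belongs to $C^{\alpha/2}\cap L^2$. For $G$ in the unit ball of this space, the integral $\int G\,(y-\zeta)^{-1}dy$ is bounded and H\"older continuous in $\zeta$ on each half-plane, uniformly in $G$. This follows from the Plemelj--Privalov theorem near $y_c$ and the Cauchy--Schwarz inequality elsewhere. As $\Delta_k^{-1}:H^{-1}\to H^1$ has norm at most one, we obtain 1 and 2. A Neumann series gives \eqref{open}.
\end{proof}

Let now $U\in\cS_R$. For $\operatorname{Re}z>0$ and $c=iz/k$ we have $z+ikU=ik(U-c)$, and we put
\[
\Psi_k(z)g=(I-T_{k,c})^{-1}\Delta_k^{-1}\Big(\frac g{z+ikU}\Big).
\]
This function of $z$ is analytic and extends continuously to $\operatorname{Re}z\ge0$. Since $z/(z+ikU)=1-U/(U-c)$, Lemma \ref{plemelj} gives
\begin{equation}\label{Psi}
\|\Psi_k(z)g\|_{H^1}\lesssim\jb z^{-1}\|\jb yg\|_{C^\alpha}.
\end{equation}
We define $\xi_j=\sum_{k\ne0}\xi_{j,k}e^{ikx}$ and the drift $\cR$ by
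\begin{equation}\label{drift}
\xi_{j,k}(y)=ik\big(\Psi_k(-ikU(y))e_{j,k}\big)(y),\qquad \cR(U)=\sum_j\Big(\xi_je_j+\frac12U''\xi_j^2\Big)_0 .
\end{equation}
We also define
\[
q_{jj'}(\tau)=\sum_{k\ne0}\big(-\partial_y\Psi_k(i\tau)e_{j,k}\big)\,\overline{ik\Psi_k(i\tau)e_{j',k}},\qquad \cT(U)=\frac1{2\pi}\sum_j\int_\R q_{jj}(\tau)\,d\tau.
\]
By \eqref{Psi}, $\|q_{jj'}(\tau)\|_{L^1\cap L^2}\lesssim\jb\tau^{-2}$.

\begin{Proposition}\label{pdrift}
The map $\cR:\cS_R\to C_b(\R)$ is bounded, and
\begin{equation}\label{lip}
\|\cR(U)-\cR(\tilde U)\|_\infty\lesssim\|U-\tilde U\|_{C^{2,\alpha/2}},\qquad U,\tilde U\in\cS_R.
\end{equation}
Moreover, if $f^j$ solves $\partial_tf^j+U\partial_xf^j=U''v[f^j]$ with $f^j(0)=e_j$, then
\begin{equation}\label{stress}
\cT(U)=\sum_j\int_0^\infty\big(u_1[f^j]\,v[f^j]\big)_0\,dt,\qquad \cR(U)=-\partial_y\cT(U).
\end{equation}
\end{Proposition}

\begin{proof}
The value $z=-ikU(y)$ corresponds to $\zeta=y$, whatever $U$ is. So the first assertions follow from Lemma \ref{plemelj} and the rapid decay of $e_{j,k}$ in $k$.

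For large $\operatorname{Re}z$, $\Psi_k(z)e_{j,k}$ is the Laplace transform of $\Delta_k^{-1}f^j_k$. By \eqref{Psi} and the Paley--Wiener theorem, $\Delta_k^{-1}f^j_k\in L^2(\R_+;H^1)$. Plancherel's identity now gives the first formula in \eqref{stress}.

For the second, fix $j$, $k$ and $y$. Write $v_k=v[f^j]_k$, let $\tilde v$ be its Laplace transform, and put $\Xi(t)=\int_0^te^{ikUr}v_k(r)\,dr$. Then $f^j_k=e^{-ikUt}(e_{j,k}+U''\Xi)$, and therefore
\[
\operatorname{Re}\big(v_k\overline{f_k^j}\big)=\frac d{dt}\Big(\operatorname{Re}(\Xi\,\overline{e_{j,k}})+\frac12U''|\Xi|^2\Big).
\]
The Laplace transform of $\Xi$ is $\tilde v(z-ikU)/z$. Hence, for $s>0$,
\[
\int_0^\infty e^{-2st}\operatorname{Re}\big(v_k\overline{f_k^j}\big)\,dt=\operatorname{Re}\big(\tilde v(2s-ikU)\overline{e_{j,k}}\big)+\frac{U''}{2\pi}\int_\R\frac{s\,|\tilde v(s+i\tau-ikU)|^2}{s^2+\tau^2}\,d\tau .
\]
As $s\downarrow0$, the right-hand side converges boundedly to $\operatorname{Re}(\xi_{j,k}\overline{e_{j,k}})+U''|\xi_{j,k}|^2/2$. We sum over $j$ and $k$ and use \eqref{taylor}.
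\end{proof}

\begin{Remark}
{\em By \eqref{stress}, $\cT(U)$ is the stationary Reynolds stress of the randomly forced linearized Euler equations, which is the quantity proposed in \cite{BNT} (see also \cite{WB}). The linearized energy balance is $\frac d{dt}\frac12\|u\|^2=-\int U'(u_1v)_0\,dy$, and it gives $\int U'\,\cT(U)\,dy=\frac12\sum_j\|u[e_j]\|^2$. As $\cT(U)\in L^1$, it follows that $\cR(U)\ne0$ unless every $e_j$ vanishes.}
\end{Remark}

\section{The limiting result for the linearized problem}\label{s4}

Given $U\in\cS_R$, we consider the Orr--Sommerfeld operator
\[
\cL_k=ikU-ikU''\Delta_k^{-1}+\nu A_k .
\]
For $\gamma=1$ and smoother profiles, resolvent bounds for $\cL_k$ are proved in \cite{CWZ,J}. Steps 1 and 3 below follow the general scheme of those papers. For $\operatorname{Re}z\ge0$ we put $d(y)=\la+|z+ikU(y)|$ and $\|F\|_*=\|F\|_\infty+\nu^M\|F\|$. Splitting the line at $d=\nu^{-2M}$, we see that
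\begin{equation}\label{star}
\|d^{-1/2}F\|\lax\|F\|_*,\qquad\text{and so, by duality,}\qquad\|g\|_{H^{-1}}\lax\|d^{1/2}g\|.
\end{equation}
We shall also use the inequality
\begin{equation}\label{unc}
\la\|g\|^2\lesssim\la\|g\|^2_{L^2(|y-y_0|\ge\la)}+\nu\|A_k^{1/2}g\|^2,\qquad y_0\in\R.
\end{equation}
It follows from Poincar\'e's inequality at the scale $\la$ and interpolation, since $\nu=\la^{2\gamma+1}$.

\begin{Theorem}\label{lin}
Let $U\in\cS_R$, $1\le|k|\lesssim K_1$ and $\operatorname{Re}z\ge0$, and let $P'=\varphi(\eta/N')$ with $N\le N'\lesssim N$. Then $z+\cL_k$ is invertible in $L^2(\R)$, and $g=(z+\cL_k)^{-1}F$ satisfies
\begin{align}
\|d^{1/2}g\|+\nu^{1/2}\|A_k^{1/2}g\|+\|\Delta_k^{-1}g\|_{H^1}&\lax\|d^{-1/2}F\|,\label{r1}\\
\|d\,P'g\|_\infty&\lax\|F\|_*,\label{r2}\\
\|\Delta_k^{-1}g-\Psi_k(z)F\|_{H^1}&\lax\la^{\alpha/8}\|F\|_{C^\alpha\cap L^2}.\label{r3}
\end{align}
\end{Theorem}

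\begin{proof}
Let $z=s+i\tau$, so that $\tau+kU(y_c)=0$, and let $\cA=z+ikU+\nu A_k$. The operator $iky+\nu A_k$ can be integrated explicitly in Fourier variables, and $U-y$ is real and bounded. So $\cA-\nu$ is maximal accretive, with the Schwartz functions as a core. In particular, $\cA$ is invertible.

\emph{Step 1.} Let $\cA g=F$ and $I=\int|F||g|$. The real part of $(\cA g,g)$ gives $s\|g\|^2+\nu\|A_k^{1/2}g\|^2\le I$. Put $\chi=\tanh((y-y_c)/\la)$. By scaling, $\|A_k^{1/2}(\chi g)\|\lesssim\|A_k^{1/2}g\|+\la^{-\gamma}\|g\|$. So the imaginary part of $(\cA g,\chi g)$ gives
\[
\int|\tau+kU|\,|\chi|\,|g|^2\lesssim I+I^{1/2}\la^{1/2}\|g\|.
\]
With \eqref{unc} we get $\la\|g\|^2\lesssim I$, and then $\|d^{1/2}g\|^2\lesssim I\le\|d^{-1/2}F\|\,\|d^{1/2}g\|$. Thus
\begin{equation}\label{airy}
\|d^{1/2}\cA^{-1}F\|+\nu^{1/2}\|A_k^{1/2}\cA^{-1}F\|\lesssim\|d^{-1/2}F\|.
\end{equation}

\emph{Step 2.} We claim that
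\begin{equation}\label{cmp}
\|\cA^{-1}F-F/(z+ikU)\|_{H^{-1}}\lax\la^{\alpha/8}\|F\|_{C^\alpha\cap L^2}.
\end{equation}
We may assume that $s>0$ and that the norm on the right is one. Let $b=kU'(y_c)$ and $z_*(y)=s+ib(y-y_c)$. By \eqref{factor}, $z+ikU=\vartheta z_*$, where $\vartheta=\theta/U'(y_c)=1+O(|y-y_c|)$. Put $G=F/\vartheta$ and $G_1=\varphi(\la^{1/4}\eta)G$, and define
\[
E(t)=\exp\Big(-\frac{\nu|b|^{2\gamma}t^{2\gamma+1}}{2\gamma+1}\Big),\qquad \Phi=\int_0^\infty e^{-z_*t}E\,dt,\qquad \Theta=-\int_0^\infty e^{-z_*t}E'\,dt .
\]
Integration by parts gives $z_*\Phi=1-\Theta$ and $|z_*\Theta|\le\|E''\|_{L^1}\lax\la$. Therefore
\[
\cA(G_1\Phi)-F=\vartheta(G_1-G)+(1-\vartheta)\Theta G_1+\nu\int_0^\infty E(t)\,\big(A_k-|bt|^{2\gamma}\big)\big(G_1e^{-z_*t}\big)\,dt .
\]
The first term is $O(\la^{\alpha/4})$ in the norm $\|\cdot\|_*$. The second has $L^2$ norm $\lax\la$. On the Fourier support of $G_1e^{-z_*t}$, the symbol of $A_k-|bt|^{2\gamma}$ is $O(\la^{-1/4}(\la^{-1/4}+|b|t)^{2\gamma-1})$, so the third has $L^2$ norm $\lax\la^{3/4}$. By \eqref{star} and \eqref{airy}, we get $\|\cA^{-1}F-G_1\Phi\|_{H^{-1}}\lax\la^{\alpha/4}$.

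Next, $\Phi-1/z_*=\int_0^\infty e^{-z_*t}(E-1)\,dt$. For $\phi\in H^1$, the Cauchy--Schwarz inequality in $t$ and Plancherel's identity give
\[
\Big|\int G_1\phi\,(\Phi-1/z_*)\,dy\Big|\lesssim\|(1-E)/t\|_{L^2(\R_+)}\|G_1\phi\|_{H^1}\lax\la^{1/4}\|\phi\|_{H^1}.
\]
Finally, $\|(G_1-G)/z_*\|_{H^{-1}}\lesssim\|G_1-G\|_{C^{\alpha/2}}\lesssim\la^{\alpha/8}$, by Lemma \ref{plemelj}. This proves \eqref{cmp}.

\emph{Step 3.} Let $T^\nu\psi=\Delta_k^{-1}\cA^{-1}(ikU''\psi)$. The equation $(z+\cL_k)g=F$ is equivalent to
\[
g=\cA^{-1}(F+ikU''\psi),\qquad (I-T^\nu)\psi=\Delta_k^{-1}\cA^{-1}F .
\]
By \eqref{cmp}, $\|T^\nu-T_{k,c}\|_{\mathcal L(H^1)}\lax\la^{\alpha/8}$. So $I-T^\nu$ has an inverse of norm at most $2R$. Now \eqref{r1} follows from \eqref{star} and \eqref{airy}, and \eqref{r3} follows from \eqref{cmp}.

By \eqref{r1} and the Sobolev inequality at the scale $\la$, we have $\la\|g\|_\infty+\|\psi\|_\infty\lax\|F\|_*$. The operators $\nu A_kP'$ and $k[U,P']$ have norm $\lax\la$ in $L^\infty$. So \eqref{r2} follows from
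\[
(z+ikU)P'g=P'(F+ikU''\psi)-\nu A_kP'g+ik[U,P']g.\qedhere
\]
\end{proof}

\section{Uniform bounds for the nonlinear problem}\label{s5}

We fix $R$ and $T$, with $\Uin\in\cS_R$, and we put
\[
t_R=\frac T\nu\wedge\inf\{t\geq0:\ U(t)\notin\cS_R\}.
\]

It is convenient to remove the roughness of the noise first. Take a mesh $\epsilon\asymp\nu^{10M}$ such that $L/\epsilon$ is an integer, and let $\beta_j^\epsilon$ be the piecewise linear interpolation of $\beta_j$ on $\epsilon\mathbb N$. With overwhelming probability, on $[0,2T/\nu]$,
\begin{equation}\label{noise}
|\beta_j-\beta_j^\epsilon|+\epsilon|\dot\beta_j^\epsilon|\le\epsilon^{1/3},\qquad \sup_{\tau\in\R}\ \sup_{|J|\le L}\Big|\int_Je^{-i\tau t}\dot\beta_j^\epsilon\,dt\Big|\le KL^{1/2},
\end{equation}
where $J$ denotes an interval. Indeed, each integral is Gaussian with variance at most $L$. When the first bound holds, the integral is at most $1$ for $|\tau|$ larger than a power of $1/\nu$. It is also Lipschitz in $\tau$ and in the endpoints of $J$, with a constant that is a power of $1/\nu$. So a union bound over a net of polynomial size suffices.

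From now on we argue pathwise, on the event where \eqref{crude} and \eqref{noise} hold. We subtract $\si_0\sqrt\nu\sum_j(\beta_j-\beta^\epsilon_j)h_j$ from $U$ and $\si\sqrt\nu\sum_j(\beta_j-\beta^\epsilon_j)e_j$ from $f$, and keep the same names for the new functions. On $[0,t_R]$ they solve \eqref{eq} and \eqref{vort} with $\beta_j^\epsilon$ in place of $\beta_j$, up to source terms that are $O(\nu^{3M})$ in $H^3$. Moreover, $U(t)\in\cS_{2R}$, by \eqref{open}.

We introduce the multipliers
\[
P_n=\one_{|k|\le8^nK_1}\,\varphi\Big(\frac\eta{8^nN}\Big),\qquad Q_n=1-P_n,\qquad P=P_{m+1},\qquad P'=P_{m+2}.
\]
Given $\bar t\le t_R$, we let $J$ range over the intervals in $[0,\bar t]$ with $|J|\le L$, and we define
\[
[g]=\sup_{J,\tau,k,y}\Big|\int_Je^{-i\tau t}g_k(t,y)\,dt\Big|,\qquad \fz=\sup_{t\le\bar t,\,k,\,y}|(Pf)_k|+\la[Pf]+[(\partial_t+U\partial_x)Pf].
\]

\begin{Theorem}\label{apriori}
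On the event where \eqref{crude} and \eqref{noise} hold, and with $\bar t=t_R$, we have
\[
\fz\lax a,\qquad \sup_{t\le t_R}\|Q_m\omega(t)\|\le\nu^M,\qquad \sup_{t\le t_R}\|f(t)\|_\infty\lax a .
\]
\end{Theorem}

The proof is a continuity argument. Throughout this section we assume that
\begin{equation}\label{boot}
\fz\le\nu^\delta\la,\qquad \sup_{t\le\bar t}\|Q_m\omega(t)\|\le\nu^M .
\end{equation}
A quantity is called \emph{negligible} if it is $O(\nu^{M/4-C})$, with $C$ independent of $M$ and $m$. As $M$ is large, such a quantity is smaller than any power of $\nu$ fixed before $M$. By interpolation between \eqref{boot} and \eqref{crude}, the functions $Q_m\omega$ and $(1-P)\omega$, and their velocities, are negligible in $H^3$, and hence in $C^1$.

\subsection{Some preliminary results}

Given $t_0\le\bar t$, we freeze the profile by setting
\[
U_*=y+\varphi(\la\eta)\big(U(t_0)-y\big),\qquad V=U-U_*,\qquad w=f-V',\qquad \bu=(V,0)+u .
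\]
Thus $\bu$ is the velocity of $w$. Since $\|U_*-U(t_0)\|_{C^{2,\alpha/2}}\lesssim\la^{\alpha/2}$, \eqref{open} shows that $U_*\in\cS_{CR}$. We only consider times with $|t-t_0|\le2L$. A hat denotes the Fourier transform in $(t,x)$, and
\[
\vs=\tau+kU_*(y).
\]
Note that the variables $\vs$ add up when two functions are multiplied. We put
\[
|g|_J=\sup_{t\in J,\,k,\,y}|g_k|+\sup_{\tau,k,y}\,(\la+|\vs|)\,|\widehat{\one_Jg}|.
\]
From the bound on the kernel of $u[\,\cdot\,]$ and the inequality $\jb{\vs(y)}\lesssim\jb{\vs(y')}\jb{k(y-y')}$ we get
\begin{equation}\label{damp}
\sup\,\jb\vs\,|\widehat{u[g]}|\lesssim\log(1/\la)\,\sup\,(\la+|\vs|)\,|\hat g| .
\end{equation}
This is the form in which inviscid damping enters the proof.

\begin{Lemma}\label{coef}
Under \eqref{boot}, for $0\le n\le m+1$,
\[
\|V\|_\infty\le\nu^\delta\la,\qquad \jb\vs\,|\widehat{\one_JPu}|\lax\fz,\qquad [(Pv\,Pf)_0]\lax\fz^2,\qquad |\nabla P_nw|_J\lax\nu^\delta .
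\]
\end{Lemma}

\begin{proof}
The function $(1-P)V$ is negligible. At time $t_0$ we have $\|PV\|_\infty\lesssim\la^2$ and $\|PV''\|_\infty\lesssim\la^\alpha$. Up to negligible terms,
\begin{equation}\label{PV}
\partial_tPV=-\nu PAU+P(Pv\,Pf)_0+\si_0\sqrt\nu\,\textstyle\sum_j\dot\beta^\epsilon_jPh_j .
\end{equation}
As $U''$ is bounded in $C^\alpha$, we have $\|\nu PAU\|_\infty\lesssim\nu N^{2\gamma-2}\lax\la^3$ and $\|\nu PAU''\|_\infty\lesssim\nu N^{2\gamma-\alpha}\lax\la^{1+\alpha}$. By \eqref{noise} and \eqref{delta},
\[
\|V\|_\infty\lax\la^2+L(\la^3+\fz^2)+\si_0\la^\gamma\La^{1/2}\lesssim\La\nu^{2\delta}\la,
\]
which gives the first bound. It follows that
\begin{equation}\label{Vf}
[V\partial_xPf]\lax\La\nu^\delta\fz .
\end{equation}
So $[(\partial_t+U_*\partial_x)Pf]\lesssim\fz$, and an integration by parts in time gives $|Pf|_J\lesssim\fz$. The second bound now follows from \eqref{damp}, and the third from
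\begin{equation}\label{conv}
\sup_{\vs}\int_\R\frac{d\vs'}{\jb{\vs-\vs'}\,(\la+|\vs'|)}\lesssim\log(1/\la).
\end{equation}

We have $\la+|\vs(y)|\lesssim(\la+|\vs(y')|)(1+|k||y-y'|/\la)$. Hence smooth multipliers at the scale $N$ increase the norm $|\cdot|_J$ at most by a factor $CK_1$ on the modes under consideration, and $|\nabla P_nf|_J\lax N\fz\lax\nu^\delta$. Finally, \eqref{PV} gives
\[
[\partial_tPV'']\lax L\la^{1+\alpha}+N^2\fz^2+\si_0\la^\gamma\La^{1/2}\lax\La\nu^{2\delta}.
\]
Thus $\|PV''\|_\infty\lax\La\nu^{2\delta}$ and $|P_nV''|_J\lax\La^2\nu^{2\delta}\le\nu^\delta$.
\end{proof}

The high frequencies will be measured in the space-time norm
\[
\|g\|_Y=\|\rho^{1/2}\hat g\|,\qquad \rho=\min(1,\tilde\rho),\qquad \tilde\rho=\frac1N+\frac{|\vs|}{\jb k}.
\]
We have $\|g\|\lesssim N^{1/2}\|g\|_Y$. Since $\rho(y)\lesssim\rho(y')(1+N|y-y'|)$, smooth multipliers in $\eta$ at the scale $N$, such as $P_n$ and $Q_n$, are bounded for this norm.

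\begin{Lemma}\label{bil}
For all $g$ and $g'$,
\begin{equation}\label{b1}
|(u[g],g')|+|(U_*''v[g],g')|\lesssim\log N\,\|g\|_Y\|g'\|_Y .
\end{equation}
Assume moreover that \eqref{boot} holds and that the frequencies of $g$ satisfy $|k|+|\eta|\lesssim N$. Then, for $n\le m+1$,
\begin{align}
\|\one_J(\nabla P_nw)\,g\|_Y&\lax\nu^\delta\|g\|_Y,\label{b2}\\
|(\one_JP\bu\cdot\nabla g,g')|&\lax\nu^\delta\|g\|_Y\|\jb kg'\|_Y .\label{b3}
\end{align}
\end{Lemma}

\begin{proof}
For fixed $\tau$ and $k\ne0$ we have $\sup_y\int e^{-|y-y'|}\rho(y')^{-1}dy'\lesssim\log N$, because $U_*$ is monotone. The Cauchy--Schwarz inequality in $(y,y')$, with the weights $\rho(y)/\rho(y')$ and $\rho(y')/\rho(y)$, gives \eqref{b1}.

The coefficients in \eqref{b2} and \eqref{b3} have $O(K_1)$ modes in $x$. So we may treat one mode $b$ of the coefficient and one mode $k$ of $g$, at a fixed $y$. Split $g=g^1+g^2$, according to whether $|\vs|\le\jb k$ or not. Then
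\begin{equation}\label{split}
\|\hat g^1\|_{L^1_\tau}\lax\jb k^{1/2}\|\rho^{1/2}\hat g\|_{L^2_\tau},\qquad \|\hat g^2\|_{L^2_\tau}\le\|\rho^{1/2}\hat g\|_{L^2_\tau}.
\end{equation}

In \eqref{b2}, Lemma \ref{coef} gives $\|b\|_\infty\lax\nu^\delta$, which takes care of $g^2$. It also gives $|\hat b|\lax\nu^\delta/(\la+|\vs_1|)$, where $\vs_1$ is the variable $\vs$ of $b$. The part of $\hat b$ with $|\vs_1|>\jb k$ has $L^2_\tau$ norm $\lax\nu^\delta\jb k^{-1/2}$, and we convolve it with $\hat g^1\in L^1_\tau$. On the rest, the weight $\rho$ of the product is $\lax\rho_g+|\vs_1|/\jb k$, where $\rho_g$ is the weight of $g$. For the first summand we use $\|\hat b\|_{L^1(|\vs_1|\le\jb k)}\lax\nu^\delta$. For the second we use $\||\vs_1|^{1/2}\hat b\|_{L^2(|\vs_1|\le\jb k)}\lax\nu^\delta$ and \eqref{split}. Young's inequality gives \eqref{b2}.

In \eqref{b3}, the term $PV\partial_xg$ contributes at most $C\|V\|_\infty N\|g\|_Y\|\jb kg'\|_Y$, which is acceptable. If $b$ is a mode of $\one_JPu$, then $\|\hat b\|_{L^\infty_\tau}+\|\hat b\|_{L^2_\tau}+\|b\|_\infty\lax\fz$. We split both $\nabla g$ and $g'$ as in \eqref{split}. We use the first, second or third of these norms according to whether two, one or none of the two factors is of type $g^1$. This gives
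\[
|(\one_JPu\cdot\nabla g,g')|\lax\fz\,\|\nabla g\|_Y\|\jb kg'\|_Y .
\]
To conclude, note that $\|\nabla g\|_Y\lesssim N\|g\|_Y$ and $N\fz\lax\nu^\delta$.
\end{proof}

\begin{Lemma}\label{high}
If $m$ is large enough, \eqref{boot} implies that $\|Q_m\omega(t_1)\|\le\nu^M/2$ for every $t_1\le\bar t$.
\end{Lemma}

\begin{proof}
We freeze the profile at $t_0=t_1$. The function $U_*-y$ has only frequencies $|\eta|\le2/\la$, and the noise is smooth in space. So $r_n:=Q_nw$ is equal to $Q_n\omega$, and \eqref{vort} becomes
\begin{equation}\label{weq}
\partial_tw+U_*\partial_xw+\nu Aw=U_*''v-\bu\cdot\nabla w+\mathcal E,\qquad \|Q_0\mathcal E(t)\|\lesssim\nu^{3M}.
\end{equation}
For $0\le n\le m$, let $N_n=8^{2m+3-n}N$, $S_n=\one_{|k|\le N_n}\varphi(\eta/N_n)$ and $\Pi_n=S_nQ_n$. The supports of the $\Pi_n$ shrink as $n$ grows. Let $\fm=1$ for $|k|>K_1$ and $\fm=1/K_1$ otherwise. We take intervals $I_n=[s_n,t_1]$, with $s_0=(t_1-L)_+\le s_1\le\dots\le s_m$ to be chosen, and we put
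\[
E_n^2=\sup_{I_n}\|r_n\|^2+\int_{I_n}\big(\la\|r_n\|^2+\nu\|A^{1/2}r_n\|^2\big)\,dt,\qquad Y_n=\sup_{J\subset I_n}\|\fm\one_J\Pi_nw\|_Y .
\]

Fix $n\ge1$, and write $r=r_{n-1}$ and $l=P_{n-1}w$. We use three facts about supports.
\begin{itemize}
\item[(a)] $Q_n$ annihilates $l$, $U_*l$, $U_*''v[l]$ and $P_{n-1}\bu\cdot\nabla l$. In particular,
\[
Q_n(\bu\cdot\nabla w)=Q_n(\bu\cdot\nabla r+Q_{n-1}\bu\cdot\nabla l).
\]
\item[(b)] Multiplication by $U_*''$, $\nabla l$ or $P\bu$ moves frequencies in the support of $S_n$ only within the set $\{S_{n-1}=1\}$. So in a pairing with such a coefficient, if one factor has its frequencies in the support of $S_n$, then $r$ can be replaced by $\Pi_{n-1}w$ in the other.
\item[(c)] Let $r^\flat=\one_{|k|>K_1}S_nr$. The frequencies of $r-r^\flat$ satisfy $|k|+|\eta|\ge N$. So its velocity, including the mean mode, has norm $O(\|r\|/N)$.
\end{itemize}

\emph{Step 1. The estimate of $Y_n$.} Let $g=\one_J\Pi_nw$ and $F=(\partial_t+U_*\partial_x)g$. Then $i\vs\hat g=\hat F$, and therefore
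\begin{equation}\label{Yest}
\fm\rho^{1/2}|\hat g|\le N^{-1/2}|\hat g|+\frac\fm{\jb k}\,\frac{\rho^{1/2}}{\tilde\rho}\,|\hat F|,\qquad \frac\fm{\jb k}\le\frac1{K_1},\qquad \frac{\rho^{1/2}}{\tilde\rho}\le\rho^{-1/2}\le N^{1/2}.
\end{equation}
The first term has $L^2$ norm $\lesssim(N\la)^{-1/2}E_{n-1}=K^{-1/2}E_{n-1}$. By \eqref{weq} and (a), $F$ is the sum of two Dirac masses at the endpoints of $J$ and of
\[
\one_J\Big(-\nu A\Pi_nw+[U_*,\Pi_n]\partial_xr+\Pi_n\big(U_*''v[r]-\bu\cdot\nabla r-Q_{n-1}\bu\cdot\nabla l+\mathcal E\big)\Big).
\]
We now bound the contribution of each term to the $L^2$ norm of \eqref{Yest}.

Since $\|\rho^{1/2}/\tilde\rho\|^2_{L^2_\tau}\lesssim\jb k\log N$, the Dirac masses contribute $O((K_1^{-1}\log N)^{1/2}E_{n-1})$. The dissipation contributes at most
\[
CK_1^{-1}(\nu N^{2\gamma+1})^{1/2}E_{n-1}=CK^{-1/2}E_{n-1}.
\]
A term $F'$ with $\|\jb k^{-1}F'\|\lesssim\|r\|/N$ at each time contributes $O(K^{-1/2}E_{n-1})$. This covers the commutator, because $U_*$ is Lipschitz. By (c), it covers the modes $|k|\le K_1$ of $U_*''v[r]$ and the term $(Q_{n-1}V)\partial_xl$. It also covers $\Pi_n\operatorname{div}(r\,(1-P)\bu)$, because $(1-P)\bu$ is negligible.

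Three terms are left, and we estimate them by duality, using (b). By \eqref{b1}, the modes $|k|>K_1$ of $U_*''v[r]$ contribute $O(K_1^{-1}\log N\,Y_{n-1})$. By \eqref{b3}, the contribution of $P\bu\cdot\nabla r$ is $\lax\nu^\delta Y_{n-1}$. The same holds for $u[r]\cdot\nabla l$, by \eqref{b1} and by \eqref{b2} applied to the test function. Altogether,
\begin{equation}\label{recY}
Y_n\lesssim K^{-1/2}(E_{n-1}+Y_{n-1})+\nu^{2M}.
\end{equation}

\emph{Step 2. The estimate of $E_n$.} Put $r^\circ=(1-Q_n^2)r$. By (a) and the identity $(\bu\cdot\nabla r,r)=0$,
\begin{align*}
\frac12\frac d{dt}\|r_n\|^2+\nu\|A^{1/2}r_n\|^2={}&([U_*,Q_n]\partial_xr,r_n)+(\bu\cdot\nabla r,r^\circ)\\
&+(U_*''v[r]-Q_{n-1}\bu\cdot\nabla l,\,Q_n^2r)+(Q_n\mathcal E,r_n).
\end{align*}
We integrate over $[s_n,t]\subset I_n$.

The first term involves only frequencies with $|k|\lesssim K_1$ and $|\eta|\ge N$, in both factors. Its integral is at most $C(K_1/N)(\nu N^{2\gamma})^{-1}E_{n-1}^2=CK^{-\gamma}E_{n-1}^2$.

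In the second term, the frequencies of $r^\circ$ lie in the support of $P_n$, so that $|k|\lesssim K_1$. By (b) and \eqref{b3}, the part with $P\bu$ gives $\lax\nu^\delta Y_{n-1}^2$. After an integration by parts, the part with $(1-P)\bu$ gives a negligible multiple of $E_{n-1}^2$.

In the third term we split the velocity of $r$ as in (c). The part $r-r^\flat$ gives $O(K^{-1}E_{n-1}^2)$. By (b), \eqref{b1} and \eqref{b2}, the part $r^\flat$ gives $O(\log N\,Y_{n-1}^2)$. Here we use that multiplication by $U_*''$ preserves $k$ and that $\fm=1$ for $|k|>K_1$.

It remains to bound $\la\int_{I_n}\|r_n\|^2$. Let $g=\one_{I_n}\one_{|k|>K_1}\Pi_nw$. For each $(\tau,k)$ we apply \eqref{unc} to $\hat g$, at the point where $\vs$ vanishes. This gives $\la\|g\|^2\lesssim Y_n^2+\nu\|A^{1/2}g\|^2$. Also $Y_n\lesssim Y_{n-1}$, because $\Pi_n=\Pi_n\Pi_{n-1}$. The rest of $r_n$ has frequencies $|k|+|\eta|\ge N$, where $\la\lesssim\nu A$. Hence
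\begin{equation}\label{recE}
E_n\lesssim\|r_n(s_n)\|+K^{-1/2}E_{n-1}+(\log N)^{1/2}Y_{n-1}+\nu^{2M}.
\end{equation}

\emph{Step 3.} If $t_1<L$, we take $s_n=0$ for all $n$, and then $\|r_n(0)\|\lesssim\nu^{2M}$. Otherwise we choose $s_n\in[s_{n-1},s_{n-1}+L/m]$ such that $\|r_n(s_n)\|^2\le(m/\La)E_{n-1}^2$. By \eqref{recY} and \eqref{recE}, the numbers $D_n=E_n+K^{1/4}Y_n$ satisfy
\[
D_n\le K^{-1/5}D_{n-1}+K\nu^{2M}.
\]
By \eqref{crude}, $D_0\le\nu^{-C}$, with $C$ independent of $m$. It suffices to take $\kappa m/5\ge2M+C$.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}

Assume \eqref{boot}. We fix $J=[t_0,t_1]$ and freeze the profile at $t_0$. Let $\cL$ act on each mode as the operator $\cL_k$ associated with $U_*$. We have $[\cL,P]P_m=0$, so that $[\cL,P]f$ is negligible. Thus, on the modes $1\le|k|\le8^{m+1}K_1$,
\begin{equation}\label{Pf}
(\partial_t+\cL)Pf=F+\si\sqrt\nu\,\textstyle\sum_j\dot\beta_j^\epsilon e_j,
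\end{equation}
where $F=-P(V\partial_xPf+Pu\cdot\nabla Pw)_{\ne}$, up to negligible terms. By Lemma \ref{coef}, \eqref{Vf} and \eqref{conv},
\begin{equation}\label{F}
[F]\lax\La\nu^\delta(\fz+a).
\end{equation}
By \eqref{crude}, the $L^2$ norms of $F$ and $Pf$ are at most $\nu^{-C}$. They give only a negligible contribution to the norms $\|\cdot\|_*$ below.

We extend $f$ and the right-hand side of \eqref{Pf} by zero to $t<0$. Let $\chi(t)$ vanish for $t\le t_0-L$, equal $1$ for $t\ge t_0$, and be affine in between. Let $g$ be the solution, vanishing in the far past, of
\[
(\partial_t+\cL)g=G:=\one_{t\le t_1}\Big(\chi F+\chi'Pf+\si\sqrt\nu\,\chi\textstyle\sum_j\dot\beta_j^\epsilon e_j\Big).
\]
Then $g=P'g=\chi Pf$ for $t\le t_1$. The function $\one_{t\le t_1}\chi$ is an average of indicator functions of intervals, and $[Pf]/L\le\fz/\La$. So \eqref{noise} and \eqref{F} give
\[
\sup_{\tau,k}\|\hat G\|_*\lax\fg:=a+\fz/\La .
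\]

By \eqref{r1}, the resolvent of $-\cL_k$ is bounded on the right half-plane. By the Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}, a strongly continuous semigroup on a Hilbert space with this property decays exponentially. Hence $\hat g=(i\tau+\cL_k)^{-1}\hat G$, and \eqref{r2} gives
\[
|P'\hat g|\lax\frac\fg{\la+|\vs|}.
\]
Fix $k$ and $y$, and consider $t\mapsto e^{ikU_*(y)t}(P'g)_k(t,y)$. On $(-\infty,t_1]$ this function is Lipschitz, with a constant that is a power of $1/\nu$. So, up to an error less than $a$, its value at $t_1$ equals its average against a smooth bump function supported in $[t_1-\nu^{q},t_1]$, for some large $q$. By Fourier inversion, this average is $\lax\fg\log(1/\nu)$. As $J$ is arbitrary, we obtain $\sup|(Pf)_k|\lax\fg$.

Now we multiply \eqref{Pf} by $\one_J$. This creates two Dirac masses in time, with coefficients $Pf(t_0)$ and $-Pf(t_1)$, which we have just bounded. Another application of \eqref{r2} gives $|Pf|_J\lax\fg$. Together with \eqref{Vf}, this yields $\fz\lax a+\fz/\La$, and so $\fz\lax a$.

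By \eqref{delta}, $a\le\La^{1/2}\nu^{2\delta}\la$. Thus, in view of Lemma \ref{high}, \eqref{boot} implies the same two inequalities with an extra factor $1/2$. Both left-hand sides are continuous in $\bar t$, because $(\partial_t+U\partial_x)Pf$ is bounded, and \eqref{boot} holds for $\bar t=0$. Hence it holds for $\bar t=t_R$. The bound on $\|f\|_\infty$ follows, as $(1-P)f$ is negligible. \qed

\section{From the SPDE on the cylinder to the SPDE on the graph}\label{s6}

We now write $(U_\nu,f_\nu)$ for the solution of \eqref{eq}, and we put
\[
U^h(t)=y+e^{-tA}(\Uin-y),\qquad Z(t)=\sum_j\int_0^te^{-(t-s)A}h_j\,dB_j(s).
\]
For $\gamma>1$, the limiting equation is
\begin{equation}\label{kin}
d\bar U=\big(-A\bar U+\cR(\bar U)\big)\,dt+\textstyle\sum_jh_j\,dB_j,\qquad \bar U(0)=\Uin .
\end{equation}

\begin{Definition}
A mild solution of \eqref{kin} is an adapted $\cS$-valued process, continuous for the norm of $C^{2,\alpha}$, such that
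\[
\bar U(t)=U^h(t)+\int_0^te^{-(t-s)A}\cR(\bar U(s))\,ds+Z(t).
\]
\end{Definition}

We have
\begin{equation}\label{smooth}
\|e^{-tA}g\|_{C^r}\lesssim(1+t^{-r/2\gamma})\|g\|_\infty,
\end{equation}
and $2+\alpha<2\gamma$. By \eqref{open} and \eqref{lip}, a pathwise contraction argument gives a unique maximal mild solution. Its lifetime is positive and is equal to $\sup_R\bar\tau_R$, where $\bar\tau_R$ is the exit time of $\bar U$ from $\cS_R$.

\begin{Theorem}\label{main1}
Assume Hypotheses \ref{H1} and \ref{H2}, with $\gamma>1$ and $\si=\si_0=1$. There is $c>0$ such that, for all $T,R,\varepsilon>0$, with overwhelming probability
\[
\sup_{t\le T\wedge\bar\tau_R}\|U_\nu(t/\nu)-\bar U(t)\|_{C^{2,\alpha}}\le\nu^c,\qquad \sup_{t\le T\wedge\bar\tau_R}\|f_\nu(t/\nu)\|_\infty\le\nu^{\frac\gamma{2\gamma+1}-\varepsilon}.
\]
\end{Theorem}

\begin{Theorem}\label{main2}
Assume Hypotheses \ref{H1} and \ref{H2}, with $\gamma=1$, and suppose that $U^h(t)$ is stable for all $t\in[0,T]$. For every $r\in(0,2)$ there is $c>0$ such that, for all $\varepsilon>0$, with overwhelming probability
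\[
\sup_{t\le T}\Big\|U_\nu(t/\nu)-U^h(t)-\si_0Z(t)-\si^2\int_0^te^{(t-s)\partial_y^2}\,\cR(U^h(s))\,ds\Big\|_{C^r}\le\si^2\nu^c
\]
and $\sup_{t\le T}\|f_\nu(t/\nu)\|_\infty\le\si\,\nu^{1/3-\varepsilon}$.
\end{Theorem}

By \eqref{open}, the assumption on $U^h$ holds for every $T$ if $\Uin-y$ is small in $C^{2,\alpha}$. When $\si_0=\si^2$, Theorem \ref{main2} says that $\si^{-2}(U_\nu(\cdot/\nu)-U^h)$ converges to the solution of the stochastic heat equation with source $\cR(U^h)$.

Both theorems rest on two lemmas, which are proved in Section \ref{s7}. They concern the difference between the true flux and the kinetic one,
\[
\Gamma(t)=(vf)_0(t)-\si^2\nu\,\cR(U(t)),\qquad t\le t_R .
\]
The modification of $(U,f)$ made in Section \ref{s5} changes $\Gamma$ by a negligible amount, so it does not affect their statements. Let $\chi$ be smooth and supported in $[0,2]$, with $\sum_{\ell\in\mathbb Z}\chi(t-\ell)^2=1$, and put $\chi_\ell(t)=\chi(t/L-\ell)$.

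\begin{Lemma}\label{window}
With overwhelming probability, for all $\ell\ge0$ such that $(\ell+2)L\le t_R$,
\[
\int\chi_\ell^2\,\Gamma\,dt=\partial_y\Gamma_\ell^1+\Gamma_\ell^2,\qquad \|\Gamma_\ell^1\|_{L^1_{\rm ul}}+\|\Gamma_\ell^2\|_\infty\lax a^2/\La .
\]
\end{Lemma}

\begin{Lemma}\label{duhamel}
For every $r\in(0,2\gamma)$ there is $c>0$, independent of $R$ and $T$, such that with overwhelming probability
\begin{equation}\label{d1}
\sup_{t\le t_R}\Big\|\int_0^te^{-\nu(t-s)A}\,\Gamma(s)\,ds\Big\|_{C^r}\le\si^2\nu^c .
\end{equation}
If $\gamma=1$, then in addition, with overwhelming probability,
\begin{equation}\label{d2}
\sup_{t\le t_R}\Big\|\int_0^te^{-\nu(t-s)A}\,(vf)_0(s)\,ds\Big\|_{C^{2,\alpha}}\le\nu^\delta .
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $\Uin\in\cS_R$. The first equation in \eqref{eq} gives
\begin{equation}\label{mild}
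U_\nu(t/\nu)=U^h(t)+\si_0Z(t)+\int_0^{t/\nu}e^{-(t-\nu s)A}(vf)_0(s)\,ds .
\end{equation}
We apply \eqref{d1} with $r=2+\alpha$ and with $2R$ in place of $R$. Let $t'=\bar\tau_R\wedge\nu t_{2R}$ and $D(t)=\|U_\nu(t/\nu)-\bar U(t)\|_{C^{2,\alpha}}$. By \eqref{lip} and \eqref{smooth},
\[
D(t)\lesssim\nu^c+\int_0^t(t-s)^{-\frac{2+\alpha}{2\gamma}}D(s)\,ds,\qquad t\le t'.
\]
The singular Gronwall lemma gives $D\lesssim\nu^c$ on $[0,t']$. By \eqref{open}, $U_\nu(t'/\nu)$ is then an interior point of $\cS_{2R}$, so that $t'=T\wedge\bar\tau_R$. This proves the first bound, with a smaller $c$. The second follows from Theorem \ref{apriori}, applied with $\iota\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By compactness and \eqref{open}, $U^h([0,T])\subset\cS_R$ for some $R$. By \eqref{mild}, \eqref{d2} and the Gaussian tails of $Z$, with overwhelming probability
\[
\|U_\nu(t/\nu)-U^h(t)\|_{C^{2,\alpha}}\le2\nu^\delta,\qquad t\le\nu t_{2R}.
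\]
As above, this forces $t_{2R}=T/\nu$. By \eqref{lip} and \eqref{smooth}, we can replace $\cR(U_\nu(s))$ by $\cR(U^h(\nu s))$ in \eqref{d1}, at the cost of an error $O(\si^2\nu^\delta)$. Together with \eqref{mild}, this gives the expansion. The bound on $f_\nu$ follows from Theorem \ref{apriori}.
\end{proof}

\begin{Remark}\label{neg}
{\em The excluded case $\gamma=\si=1$ is different already at the level of equation \eqref{kin}. At the Couette flow, \eqref{drift} reduces to
\[
\xi_{j,k}=-\frac{\mathcal H_ke_{j,k}+i\pi\operatorname{sgn}(k)\,e_{j,k}}{2|k|},\qquad \mathcal H_kg(y)={\rm p.v.}\!\int e^{-|k||s|}g(y+s)\,\frac{ds}s .
\]
Differentiate \eqref{drift} at this profile in the direction $-n^{-2}\cos ny$, whose second derivative is $\cos ny$, and let $n\to\infty$. For $k>0$, the Riemann--Lebesgue lemma shows that the variation of $\xi_{j,k}$ is $-\frac{i\pi}{2k}e^{iny}\xi_{j,k}+o(1)$. So the variation of $\cR$ has the form $D(y)\cos ny+\tilde D(y)\sin ny+o(1)$, with
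\[
D=\sum_j\sum_{k\ne0}\frac{|\mathcal H_ke_{j,k}|^2-\pi^2|e_{j,k}|^2}{8k^2}.
\]
If the $e_j$ are even in $y$ and large, then $1+D(0)<0$. For $\gamma=1$, the linearization of \eqref{kin} then has a negative diffusion coefficient near $y=0$.}
\end{Remark}

\section{Proof of Lemmas \ref{window} and \ref{duhamel}}\label{s7}

We work with the modified solution of Section \ref{s5}, on the event of Theorem \ref{apriori}.

\begin{proof}[Proof of Lemma \ref{window}]
We freeze the profile at $t_0=\ell L$. The objects $\cL_k$, $\Psi_k$ and $q_{jj'}$ are those of $U_*$. Let $b_j(\tau)$ be the Fourier transform of $\chi_\ell\dot\beta_j^\epsilon$. By \eqref{noise}, $\si\sqrt\nu\,|b_j|\lax a$. By \eqref{Pf},
\begin{equation}\label{rep}
\widehat{\chi_\ell Pf}=P'(i\tau+\cL_k)^{-1}\Big(\si\sqrt\nu\,\textstyle\sum_jb_je_{j,k}+\hat G\Big),\qquad G=\chi_\ell F+\chi_\ell'Pf .
\end{equation}
The functions $\chi_\ell$ and $L\chi_\ell'$ have bounded variation, so \eqref{F} and Theorem \ref{apriori} give $\|\hat G\|_*\lax a/\La$. By \eqref{r2} and \eqref{damp}, the velocity of the term with $\hat G$ is $\lax a\La^{-1}\jb\vs^{-1}$. Its norm in $L^2_{\rm ul}$, with integration also over $\tau$, is therefore $\lax a/\La$.

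For the other term in \eqref{rep} we have
\[
\big\|(-\partial_y,ik)\big(P'\Delta_k^{-1}(i\tau+\cL_k)^{-1}-\Psi_k(i\tau)\big)e_{j,k}\big\|\lax\min\big(\la^{\alpha/8},\jb\tau^{-1}\big).
\]
The first bound follows from \eqref{r3}, since by \eqref{r1} the removal of $P'$ costs $\lax N^{-1}\la^{-1/2}$. The second follows from \eqref{Psi}, \eqref{r1} and the identity $i\tau(i\tau+\cL_k)^{-1}=I-(i\tau+\cL_k)^{-1}\cL_k$. The $L^2_\tau$ norm of the right-hand side is $\lax\la^{\alpha/16}\le1/\La$.

Define $u^\ell=(u_1^\ell,v^\ell)$ by $\widehat{u^\ell}=\sum_jb_j(\tau)(-\partial_y,ik)\Psi_k(i\tau)e_{j,k}$. The function $(1-P)u$ and the modes $|k|>K_1$ of the $e_j$ are negligible. So we have proved that
\[
\|\chi_\ell u-\si\sqrt\nu\,u^\ell\|_{L^2_{\rm ul}}\lax a/\La,\qquad \si\sqrt\nu\,\|u^\ell\|\lax a .
\]
By Plancherel's identity,
\begin{equation}\label{quad}
\Big\|\int\chi_\ell^2(u_1v)_0\,dt-\si^2\nu X_\ell\Big\|_{L^1_{\rm ul}}\lax\frac{a^2}\La,\qquad X_\ell=\frac1{2\pi}\sum_{j,j'}\int b_j\overline{b_{j'}}\,q_{jj'}\,d\tau .
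\end{equation}

We now show that $X_\ell$ is concentrated. The time $\ell L$ is a point of the mesh. So $U_*$ is determined by the noise up to that time, and the $b_j$ are independent of it. We condition on this past, on the event $\{U(\ell L)\in\cS_R\}$. Let $\mathsf E$ be the orthogonal projection of $L^2(\R)$ onto the functions that are constant on the intervals of the mesh.

For each $y$, $X_\ell(y)$ is a quadratic form in white noise, given by the operators $\mathsf E\chi_\ell\,q_{jj'}(-i\partial_t,y)\,\chi_\ell\mathsf E$. Their squared Hilbert--Schmidt norms are at most $CL\int|q_{jj'}(\tau,y)|^2d\tau$. So the variance of $X_\ell$ in $L^2(\R)$ is $O(L)$. Its mean is
\[
\frac1{2\pi}\sum_j\int\|\mathsf E(\chi_\ell e^{-i\tau\,\cdot})\|^2\,q_{jj}(\tau)\,d\tau=\|\chi_\ell\|^2\,\cT(U_*)+O(L\epsilon)
\]
in $L^2(\R)$, because $0\le\|\chi_\ell\|^2-\|\mathsf E(\chi_\ell e^{-i\tau\,\cdot})\|^2\lesssim L\min(1,\epsilon^2\jb\tau^2)$. All moments are equivalent in the second Hilbert-valued Wiener chaos, and there are $O(1/\nu)$ values of $\ell$. Hence, with overwhelming probability, for all of them
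\[
\big\|X_\ell-\|\chi_\ell\|^2\,\cT(U_*)\big\|\le KL^{1/2}\le L/\La .
\]

We insert this in \eqref{quad} and differentiate in $y$. By \eqref{taylor} and \eqref{stress}, we obtain the statement with $\cR(U_*)$ in place of $\cR(U(t))$. Finally, $V$ is bounded in $C^{2,\alpha}$ and $\|V\|_\infty\le\la$. So \eqref{lip} and interpolation give $\|\cR(U(t))-\cR(U_*)\|_\infty\lesssim\la^{\alpha/5}\le1/\La$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{duhamel}]
Let $\mathcal P_\mu$, $\mu=1,2,4,\dots$, be an inhomogeneous Littlewood--Paley decomposition in $y$. Fix $t\le t_R$ and put $\mathcal B_\mu(s)=e^{-\nu(t-s)A}\mathcal P_\mu$. As operators in $L^\infty$, for some $c_1>0$,
\[
\|\mathcal B_\mu(s)\|+(\nu\mu^{2\gamma})^{-1}\|\mathcal B_\mu'(s)\|\lesssim e^{-c_1\nu\mu^{2\gamma}(t-s)},\qquad 0\le s\le t .
\]

By Lemma \ref{coef} and Theorem \ref{apriori}, $[(Pv\,Pf)_0]\lax a^2$. We cut $[0,t]$ into intervals of length $L$ and integrate by parts on each of them. This gives
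\[
\Big\|\int_0^t\mathcal B_\mu\,(Pv\,Pf)_0\,ds\Big\|_\infty\lax a^2\Big(1+\frac1{\nu L\mu^{2\gamma}}\Big)=a^2+\si^2\mu^{-2\gamma},
\]
and the left-hand side vanishes unless $\mu\lesssim N$. The function $(vf)_0-(Pv\,Pf)_0$ is negligible in $C^1$, and $\cR(U)$ is bounded. Therefore
\begin{equation}\label{coarse}
\Big\|\int_0^t\mathcal B_\mu\,(vf)_0\,ds\Big\|_\infty+\Big\|\int_0^t\mathcal B_\mu\Gamma\,ds\Big\|_\infty\lax\si^2\mu^{-2\gamma}+a^2\one_{\mu\lesssim N}.
\end{equation}
For $\mu\gg N$, the first term on the left is in fact a negligible multiple of $\mu^{-2\gamma-1}$. If $\gamma=1$, we multiply this first term by $\mu^{2+\alpha}$ and sum over $\mu$. The result is $\lax\La\si^2\la^{-\alpha}\le\La\si\le\La\nu^{2\delta}$, since $\alpha<3p$. This proves \eqref{d2}.

For \eqref{d1} we need a better bound at low frequencies. On $[0,t]$, the sum of the $\chi_\ell^2$ with $\ell\ge0$ and $(\ell+2)L\le t$ is equal to one, except on two intervals of length at most $2L$. As $\|\int_J\Gamma\,ds\|_\infty\lax a^2$ for $|J|\le L$, these two intervals contribute $\lax a^2$. For the same reason, replacing $\mathcal B_\mu(s)$ by $\mathcal B_\mu(\ell L)$ in $\int\chi_\ell^2\,\mathcal B_\mu\Gamma\,ds$ costs $\lax a^2\nu L\mu^{2\gamma}\le a^2\mu^{2\gamma}/\La$. The operator $\mathcal B_\mu(\ell L)\partial_y$ has norm $O(\mu^2)$ from $L^1_{\rm ul}$ to $L^\infty$, and there are $O(1/(\nu L))$ values of $\ell$. So Lemma \ref{window} gives
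\begin{equation}\label{fine}
\Big\|\int_0^t\mathcal B_\mu\Gamma\,ds\Big\|_\infty\lax\si^2\mu^{2\gamma}/\La .
\end{equation}

We use \eqref{fine} for $\mu\le\La^{1/4\gamma}$ and \eqref{coarse} for the other values of $\mu$. Then
\[
\Big\|\int_0^te^{-\nu(t-s)A}\Gamma\,ds\Big\|_{C^r}\lesssim\sum_\mu\mu^r\Big\|\int_0^t\mathcal B_\mu\Gamma\,ds\Big\|_\infty\lax\si^2\Big(\La^{-\frac{2\gamma-r}{4\gamma}}+\La\la^{2\gamma-r}\Big).
\]
We choose $\iota$ so small that $\La^2\la^{2\gamma-r}\le1$, and then $\kappa$ small enough. This gives \eqref{d1}, with $c=\iota(2\gamma-r)/(8\gamma)$.
\end{proof}

\end{document}
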